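# The asymptotic dimension of Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite asymptotic dimension is one of the main consequences of the hierarchy machinery for mapping class groups. We show that every Artin group on $n$ generators has asymptotic dimension at most $9n^2$. In particular, all Artin groups are exact. We construct actions on CAT($-1$) spaces whose stabilizers are built from Artin groups of smaller rank, and we show that finite asymptotic dimension passes from the stabilizers of such an action to the whole group.

## 1. Introduction

Artin groups generalize braid groups, and much of their study asks which properties of mapping class groups they share. The $K(\pi,1)$ conjecture is now a theorem [Del, PS, OAI1], while some Artin groups are known not to be CAT(0) [OAI2].

Their large-scale geometry is less well understood. Mapping class groups have finite asymptotic dimension [BBF], and so do Coxeter groups [DJ]. For Artin groups, this is known in types $A$, $B$, $\tilde A$ and $\tilde C$ [BF] and for some other families, including right-angled and extra-large type groups [BD, HMS, BHS, Tse]. To our knowledge, the published results cover neither $E_8$ nor $\tilde E_8$. Exactness, which is weaker, is known for groups of FC type [GN] and of almost large type [BCGO].

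Recently, Ragosta constructed a marking graph for finite-type Artin groups [Rag]. She proposed it as a step toward deciding whether all Artin groups are hierarchically hyperbolic. A positive answer would imply finite asymptotic dimension [BHS]. We prove this consequence directly.

**Theorem A.** *An Artin group on $n$ generators has asymptotic dimension at most $9n^2$. If it is of finite type, it has asymptotic dimension at most $3n^2$.*

The quadratic growth matches the bound for mapping class groups in [BHS]. The following is immediate from [HR, Oza, Yu].

**Corollary B.** *Every finitely generated Artin group has Property A, has an exact reduced $C^*$-algebra, embeds coarsely in Hilbert space, and satisfies the coarse Baum–Connes conjecture.*

### 1.1. Additional results and an overview of the proof

**1.1.1. Actions on CAT($-1$) spaces.** The proof is an induction over actions of the following kind.

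**Definition 1.1.** An isometric action of a finitely generated group $G$ on a complete CAT($-1$) space $X$ is *tame of dimension $d$* if the following hold.

1. Every orbit is discrete, and $X/G$ has covering dimension at most $d$.
2. There is a $G$-invariant family of nonempty closed convex sets, called *cusps*, which lie in finitely many orbits and are at pairwise distance at least $100$. The complement of their union has relatively compact image in $X/G$.

There may be no cusps. The stabilizers of points and of cusps are the *local groups*.

**Theorem C.** *If $G$ has a tame action of dimension $d$ whose local groups have asymptotic dimension at most $m$, then $\operatorname{asdim}G\le m+2d+3$.*

No local compactness or acylindricity is assumed. The outline of the proof follows the arguments for trees [BD], relatively hyperbolic groups [Osi] and curve graphs [BF]; see also [Bel] for complexes of groups. The main point is to control the set of elements that move a base point a bounded distance, which we do using uniform convexity.

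**1.1.2. Negatively curved models.** In finite type, let $P_\Gamma$ be the pure Artin group. It splits as $\mathbb Z\times\overline P_\Gamma$ when $\Gamma$ is connected.

**Theorem D.** *Let $A_\Gamma$ be irreducible of rank $n\ge2$.*

1. *If $\Gamma$ is of finite type, then $\overline P_\Gamma$ has a tame action of dimension $2n-2$. Its local groups are pure finite-type Artin groups of rank less than $n$.*
2. *If $\Gamma$ is of type $\tilde D$ or $\tilde E$, then a group commensurable with $A_\Gamma$ has a tame action of dimension $2n-2$. Its point stabilizers are as in (1). Its cusp stabilizers are isomorphic to $\mathbb Z\times\overline P_{A_{p_1}}\times\overline P_{A_{p_2}}\times\overline P_{A_{p_3}}$, where $p_l\ge2$ and $\sum p_l=n+1$.*
3. *If $\Gamma$ is neither finite nor affine, then $A_\Gamma$ has a tame action of dimension $n-1$. Its local groups are proper parabolic subgroups.*

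The remaining affine groups embed in those covered by (1) and (2). Parts (1) and (2) use the complex hyperbolic metrics of Couwenberg, Heckman and Looijenga [CHL, HL], which extend those of Deligne–Mostow and Thurston [Thu]. Part (3) perturbs the angles of a simplex, as Moussong did for Coxeter groups [Mou].

**1.1.3. Dunkl cones.** All three constructions need the same local input. A finite reflection arrangement carries a family of flat cone metrics $h_t$, $0\le t<1$, described in Section 2.4.

**Proposition E.** *The metric completion of the universal cover of the arrangement complement, with the metric $h_t$, is CAT(0).*

The case $t=0$ is the statement conjectured in [All], and it is closely related to conjectures in [CD, PP]. We need every $t$. We shrink the link by increasing $t$ and follow a shortest closed geodesic, a method that goes back to [Bow] and was used in low dimensions in [PP].

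**1.1.4. Connections to hierarchical hyperbolicity.** The spaces in Theorem D play the role of curve complexes, and passing to a local group corresponds to cutting a surface. We do not construct subsurface projections or prove a distance formula. In particular, we do not prove that Artin groups are hierarchically hyperbolic.

**1.1.5. Structure of the paper.** Section 2 collects background. Theorem C is proved in Section 3 and Proposition E in Section 4. Sections 5, 6 and 7 prove parts (1), (3) and (2) of Theorem D. We deduce Theorem A in Section 8.

## 2. Background

### 2.1. Artin groups

Let $\Gamma$ be a Coxeter graph with vertex set $S$ and labels $m_{ss'}$. The *rank* of $A_\Gamma$ is $n=|S|$. For $T\subseteq S$, the subgroup $A_T$ generated by $T$ is the Artin group of the induced subgraph, and $A_T\cap A_U=A_{T\cap U}$. In finite and affine type, $A_\Gamma$ is the fundamental group of the complexified mirror complement modulo the Coxeter group, and the proper subgroups $A_T$ are local fundamental groups [vdL].

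Let $\sigma$ be a simplex with facets indexed by $S$. The *Artin complex* $\mathcal D_\Gamma$ is the quotient of $A_\Gamma\times\sigma$ in which a point lying on exactly the facets in $T$ has stabilizer $A_T$. The link of the corresponding face is $\mathcal D_T$. The complex is a join if $\Gamma$ is disconnected, and it is simply connected if $n\ge3$ [BH, II.12].

### 2.2. Asymptotic dimension

A family of subsets of a metric space is *$R$-disjoint* if distinct members are more than $R$ apart. A space has $\operatorname{asdim}\le m$ if, for every $R$, it is covered by $m+1$ $R$-disjoint families of uniformly bounded sets. A collection of spaces satisfies this *uniformly* if the bounds can be chosen independently of the space.

For countable groups, asymptotic dimension is monotone under inclusion, subadditive under products, and invariant under commensurability. A finite union has the largest dimension of its pieces. These facts and the next are in [BD].

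**Theorem 2.1** (Union theorem). *Suppose $Y=\bigcup Y_\alpha$, where $\operatorname{asdim}Y_\alpha\le m$ uniformly. Suppose that for every $R$ there is a set $Z$ with $\operatorname{asdim}Z\le m$ such that the sets $Y_\alpha\setminus Z$ are $R$-disjoint. Then $\operatorname{asdim}Y\le m$.*

**Lemma 2.2.** *Suppose that for every $R$, the space $Y$ is covered by $e+1$ $R$-disjoint families whose members have $\operatorname{asdim}\le m$ uniformly. Then $\operatorname{asdim}Y\le e+m$.*

*Proof.* We use the Kolmogorov trick [BDLM, Theorem 2.4 and its proof]. Starting from a larger scale, it gives $e+m+1$ $R$-disjoint families that cover each point at least $m+1$ times. Their members lie in bounded neighborhoods of the original sets. It also covers each of these members, at least $e+1$ times, by $e+m+1$ $R$-disjoint families of uniformly bounded sets. Each point has an index common to both covers, so we may intersect the families with equal indices. ∎

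### 2.3. Upper curvature bounds

We use [BH] for the link condition and the Cartan–Hadamard theorem. All polyhedral complexes have finitely many shapes. In a CAT(0) space, the sum of the squares of the diagonals of a quadrilateral is at most that of its sides. Four equally spaced points on an isometrically embedded circle violate this *quadrilateral inequality* by a factor of $2$.

Suppose a piecewise spherical complex is locally CAT(1) but not CAT(1). Then it has a shortest isometrically embedded circle, of length $\ell<2\pi$, and all triangles of perimeter less than $\ell$ satisfy the CAT(1) inequality [BH, II.4.16, II.5.4 and their proofs]. We set $\ell=2\pi$ if the complex is CAT(1).

**Lemma 2.3.** *Let $d_t$ be a family of locally CAT(1) piecewise spherical metrics on one space, varying continuously in the bi-Lipschitz sense. Suppose $\ell(t)<2\pi$, and let $\gamma$ be a shortest circle for $d_t$. Then $\ell$ is continuous at $t$, and $\ell(t')\le\operatorname{length}_{t'}(\gamma)$ for $t'$ near $t$.*

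*If the lengths of these circles always have nonpositive upper right derivative, then $\ell$ is nonincreasing from the time it is less than $2\pi$.*

*Proof.* Write $\ell=\ell(t)\le\ell_0<2\pi$, and suppose $d_{t'}$ is $\lambda$-bi-Lipschitz to $d_t$. Choose equally spaced points $x_1,\dots,x_4$ on $\gamma$. If $\ell(t')>\operatorname{length}_{t'}(\gamma)$, then the triangles $x_1x_2x_3$ and $x_1x_4x_3$ satisfy the CAT(1) inequality for $d_{t'}$. The midpoint $y$ of $[x_1,x_3]$ then satisfies
$$\cos d_{t'}(y,x_i)\ge\frac{\cos(\lambda\ell/4)}{\cos(\ell/4\lambda)},\qquad i=2,4.$$
This contradicts $d_{t'}(x_2,x_4)\ge\ell/2\lambda$ once $\lambda$ is close to $1$ in terms of $\ell_0$ alone.

Exchanging $t$ and $t'$ gives continuity. The uniformity of $\lambda$ shows that $\{\ell\le\ell_0\}$ is closed, and the last statement follows. ∎

**Theorem 2.4** ([All, Theorem 3.1]). *Let $Z$ be a complete geodesic space and $D\subseteq Z$ a nonempty closed convex set. Suppose that:*

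- *geodesic triangles with a vertex in $D$ satisfy the CAT($-1$) inequality;*
- *the completed tangent cones at points of $D$ are CAT(0);*
- *for some $\lambda>0$, the closed ball of radius $\lambda\,d(x,D)$ about each $x\notin D$ is CAT($-1$).*

*Then $Z$ is CAT($-1$).*

The *completed cover* of a Riemannian manifold $N^\circ$ is the metric completion of its universal cover. For us, $N^\circ$ is the complement of a divisor in a complex manifold $N$, the metric extends to a complete length metric on $N$, and the local fundamental groups inject into $\pi_1(N^\circ)$. The completed cover is then locally the completed cover of a local model. It is simply connected, since loops can be pushed off the singular set. The deck group has discrete orbits, its quotient is $N$, and its point stabilizers are the local fundamental groups.

### 2.4. Dunkl connections

Let $W$ be an irreducible finite Coxeter group acting on its complexified reflection representation $V$. Let $M$ be the complement of the mirrors $H=\ker\alpha_H$, and let $P_H$ be the orthogonal projection onto $H^\perp$. Fix $W$-invariant numbers $\kappa_H>0$, normalized so that $\sum\kappa_HP_H=1$. The *Dunkl connection of weight $t$* is
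$$\nabla^t=d-t\sum_H\kappa_HP_H\,d\log\alpha_H .$$
It is flat and torsion-free. Throughout, $c=1-t$. The radial vector field $v$ satisfies $\nabla^tv=c\cdot\mathrm{id}$.

**Theorem 2.5** ([CHL, Theorem 3.1 and §3.5]). *If $\dim V\ge2$, there are nonzero $\nabla^t$-parallel Hermitian forms $h_t$, depending real-analytically on $t\ge0$, such that $h_t>0$ for $t<1$ and $h_1\ge0$ has kernel $\mathbb Cv$.*

In rank one, take $h_t=|v|^{-2t}|dv|^2$. For $0\le t<1$, we call $(V,h_t)$ a *Dunkl cone*. Put $E=v/c$ and $\rho=h_t(E,E)$. Then $\rho$ is the squared distance from the origin, and
$$\rho(\lambda v)=|\lambda|^{2c}\rho(v),\qquad h_t(w,w)=\rho_{w\bar w}.$$
Subscripts denote derivatives in the linear coordinates of $V$. The completed cover $X_t$ of $(M,h_t)$ is a Euclidean cone, and we write $L_t$ for its link.

Local fundamental groups inject into $\pi_1(M)=P_\Gamma$, since forgetting the mirrors that miss a point gives a retraction. The same argument in an affine chart applies to $\pi_1(\mathbb P(M))=\overline P_\Gamma$.

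## 3. Tame actions

In this section we prove Theorem C. Fix a tame action and a word metric on $G$.

### 3.1. Midpoints

**Lemma 3.1.** *Let $K$ be a point or a cusp, and let $f=d(K,\cdot)$.*

1. *For each $D>0$ there is $\eta(D)>0$ with the following property. Suppose $d(x,y)\ge D$, and put $r=\max(f(x),f(y))$. If $K$ is a point or $r\ge1$, then $f\le r-\eta(D)$ at the midpoint of $[x,y]$.*
2. *Let $C\ne C'$ be cusps, and let $z$ be the midpoint of a segment between them of length at most $d(C,C')+1$. Then $f(z)\le\max(d(K,C),d(K,C'))-2$.*

*Proof.* For (1), Reshetnyak's majorization theorem reduces us to a point or segment $K$ in the hyperbolic plane. There the value of $\cosh f$, respectively $\sinh f$, at the midpoint is at most $1/\cosh(D/2)$ times its larger value at the endpoints.

For (2), note that the maximum is at least $50$. Choose $y\in C$ and $y'\in C'$ almost closest to $K$, with projections $\bar y,\bar y'\in K$. Quadrilaterals are $2$-slim and cusps are convex. Hence $z$ is within $2$ of a point of $[y,y']$, and that point is at least $40$ from $y$ and from $y'$. It is in turn within $2$ of $[y,\bar y]$, $[y',\bar y']$ or $K$. Each case gives the claim. ∎

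For $x\in X$, let $D\le1$ be a positive lower bound for the distances between distinct points of $Gx$. Put $\varepsilon=\min(D/4,\eta(D)/2)$ on this orbit, and put $\varepsilon=1$ on cusps.

By compactness, finitely many orbits of the balls $B(x,\varepsilon(x))$ cover the preimage of the compact set in Definition 1.1. We call their centers, together with the cusps, *sites*. We may assume some site $o$ is a point. Choose a representative $s_i$ of each orbit of sites, including $o$. For $s=gs_i$, write $[s]=g\operatorname{Stab}(s_i)\subseteq G$.

### 3.2. Neighborhoods of sites

**Proposition 3.2.** *Fix a site $K$, and put $\Phi(s)=d(K,s)-\varepsilon(s)$. For every $r$, the set*
$$G(r)=\bigcup_{\Phi(s)\le r}[s]$$
*has asymptotic dimension at most $m$.*

*Proof.* If $K$ is a point, then $G(r)$ is empty for $r<-1$. If $K$ is a cusp, we start from $r=1$. The only cusp with $\Phi\le1$ is $K$. If $gs_i$ and $g's_i$ are points with $\Phi\le1$, then $d(K,g'g^{-1}K)\le4$, so $g'g^{-1}$ stabilizes $K$. Thus $G(1)$ lies in a bounded neighborhood of $\operatorname{Stab}(K)$.

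Let $\varepsilon_0$ be the least value of $\varepsilon$ on sites. We assume the claim for $r$ and prove it for $r+\varepsilon_0$. It suffices to treat the sites in one orbit $Gs_i$. Their cosets are all isometric to one local group.

Fix $R$. For each $h\in G$ with $|h|\le R$ and $hs_i\ne s_i$, choose a midpoint $z_h$ for $s_i$ and $hs_i$ as in Lemma 3.1. Choose a site $u_h$ with $d(z_h,u_h)<\varepsilon(u_h)$. There are finitely many such $h$, so some $R'$ bounds all the distances $d(1,[u_h])$.

Now suppose $g,gh\notin G(r)$, where $|h|\le R$, and suppose $gs_i$ and $ghs_i$ are distinct sites with $\Phi\le r+\varepsilon_0$. Lemma 3.1 gives
$$\Phi(gu_h)\le d(K,gz_h)\le\bigl(r+\varepsilon_0+\varepsilon(s_i)\bigr)-2\varepsilon(s_i)\le r .$$
So $g$ is within $R'$ of $G(r)$. The cosets therefore become $R$-disjoint once we remove the $R'$-neighborhood of $G(r)$, and Theorem 2.1 applies. ∎

### 3.3. Proof of Theorem C

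The compact set in Definition 1.1 has dimension at most $d$. It is therefore covered by $d+1$ finite families of pairwise disjoint closed sets, each set lying in the image of a ball $B(s,\varepsilon(s))$ about a point site. Pull these sets back to $X$, split them among the balls, and add the cusps as one more family. For some $\delta>0$, this covers $X$ by $d+2$ $\delta$-disjoint families. Each member lies within $1$ of a site.

Fix $R$, and let $N$ be large. For $g\in G$, put $j(g)=\lfloor d(o,go)/N\rfloor$. Let $p(g)$ be the point of $[o,go]$ at distance $N\max(j(g)-1,0)$ from $o$.

Suppose $d(g,g')\le R$. For $N$ large, we have $|j(g)-j(g')|\le1$. If $j(g)=j(g')$, then CAT($-1$) comparison also gives $d(p(g),p(g'))<\delta$. Consequently, the sets
$$\{g: j(g)=j,\ p(g)\in U\}$$
form an $R$-disjoint family when $j$ has fixed parity and $U$ ranges over one of our $d+2$ families.

Each of these sets is contained in $\{g:d(go,s)\le2N+1\}$ for some site $s$. Up to left translation there are finitely many sets of the latter form, and they have dimension at most $m$ by Proposition 3.2. Lemma 2.2 with $e=2d+3$ finishes the proof. ∎

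## 4. Dunkl cones

### 4.1. Local structure

A *Dunkl product* is a product of the trivial connection on $\mathbb C^q$ with Dunkl connections of weights in $[0,1)$ on spaces $V_i$. The next lemma is a variant of the local decomposition in [CHL].

**Lemma 4.1.** *Let $\nabla=d-\sum A_H\,d\log\alpha_H-B$ be flat and torsion-free near the origin, with $A_H$ and $B$ holomorphic. Suppose $\nabla^0=d-\sum A_H(0)\,d\log\alpha_H$ is a Dunkl product. Then $\nabla=\nabla^0$ in suitable holomorphic coordinates, which preserve each $H$ with $A_H(0)\ne0$. The coordinates depend analytically on parameters.*

*Proof.* Let $\mathcal R$ be the radial field, and let $\Lambda=\sum A_H(0)$. The eigenvalues of $\Lambda$ lie in $[0,1)$. Solving along rays gives a holomorphic gauge transformation $F$, with $F(0)=1$, after which the connection form $\Omega$ satisfies $\Omega(\mathcal R)=\Lambda$. Flatness then gives $\mathcal L_{\mathcal R}\Omega=[\Lambda,\Omega]$, so $\Omega$ has no homogeneous terms of positive degree. Thus $F$ carries $\nabla$ to $\nabla^0$.

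Regard $F$ as a vector-valued $1$-form. It is $\nabla^0$-closed because $\nabla$ is torsion-free. Solve
$$(\mathcal R-\Lambda)e=(1-\Lambda)F(\mathcal R)$$
for a holomorphic function $e=x+O(|x|^2)$. The form $\beta=\nabla^0e-(1-\Lambda)F$ is closed and vanishes on $\mathcal R$, so $\mathcal L_{\mathcal R}\beta=\Lambda\beta$. Its terms have degree at least $1$, so $\beta=0$.

The vector field $F^{-1}e$ therefore has parallel covariant derivative, and its flow preserves $\nabla$. Its linear part is the identity, so Poincaré's theorem linearizes it. In the new coordinates, $\nabla$ is scale-invariant and hence equals its scaling limit $\nabla^0$. Its polar hypersurfaces are smooth and scale-invariant, hence linear. ∎

Consider a Dunkl product with positive weights. The central loop in $V_i$ has nontrivial scalar monodromy on that factor only, so the factors are orthogonal for any parallel Hermitian form $h$. A parallel endomorphism of $TV_i$ commutes with the local monodromy, so it extends across the mirrors. It is homogeneous of degree zero, hence constant, and it commutes with each $P_H$, hence is scalar. It follows that $h=h_0\oplus\bigoplus\lambda_ih_i$, with $h_0$ constant. In particular, $h_t$ is $W$-invariant.

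If a vector field satisfies $\nabla v=c\cdot\mathrm{id}$, then $v=e+c(z+\sum E_i)$, where $z$ is the coordinate on $\mathbb C^q$ and $e\in\mathbb C^q$. Hence
$$h(v,v)=h_0(e+cz,e+cz)+c^2\sum\lambda_i\rho_i. \tag{4.1}$$

Apply Lemma 4.1 at a nonzero point of $V$. It shows that $(V,h_t)$ is locally a product of $\mathbb C^q$ and Dunkl cones of smaller rank. Their weights are at most $\kappa t$, for a constant $\kappa<1$. By induction, the distance function of $h_t$ extends to $V$ and is jointly continuous in $t$. The unit sphere is a spherical cone manifold with angle $2\pi(1-t\kappa_H)$ along $H$, so it can be triangulated [Thu, LP]. Thus $L_t$ is a piecewise spherical complex.

**Lemma 4.2.** *Let $\dim V\ge2$. After rescaling $h_t$ by a constant, $\phi_t=c^{-1}\log(h_t(v,v)/c)$ is analytic for $t$ near $1$. It defines a Kähler metric $\bar g_t=\partial\bar\partial\phi_t$ on $\mathbb P(M)$.*

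*Each point of $\mathbb P(V)$ has a chart, analytic in $t$, in which*
$$\phi_t=c^{-1}\log(1+c\rho')$$
*up to the real part of a holomorphic function. Here $\rho'$ is the squared norm on a product of $\mathbb C^q$ and Dunkl cones of smaller rank, whose weights are bounded away from $1$.*

*Proof.* The function $h_t(v,v)/c$ is analytic in $t$. Its $(1,0)$-differential is $h_t(\cdot,v)$, so at $t=1$ it is a nonnegative constant. If this constant were zero, then by (4.1), $\rho$ would extend to $t=1$ as a bounded plurisubharmonic function on $\mathbb P(M)$. It would be constant, contradicting $h_1\ne0$. We normalize the constant to be $1$.

In (4.1), the functional $h_0(\cdot,e)/c$ is analytic at $t=1$, and there it takes the value $1$ on $e$. Restricting $z$ to its kernel gives a slice transverse to $v$. On this slice, $h_t$ is positive definite for $t$ near $1$, and (4.1) has the stated form. ∎

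### 4.2. A Hessian inequality

**Proposition 4.3.** *For $0<t<1$, we have $|\rho_{ww}|\le\frac tc\,\rho_{w\bar w}$ on $M$ for every $w\in V$.*

*Proof.* In rank one this is an equality. Otherwise, by continuity we may assume that $w\in M$ and that the line $v+zw$ meets the mirrors at distinct points $z_H$. Put $u(z)=\rho(v+zw)$ and $f=u_{z\bar z}$.

By Lemma 4.1, near $z_H$ the form $h_t$ is $\operatorname{diag}(1,\dots,1,|z-z_H|^{-2t\kappa_H})$ in a holomorphic frame. At infinity, $h_t$ is comparable to $|z|^{-2t}$ times a constant form, and $u_{zz}=O(|z|^{-2t})$.

*Step 1: a negative Hermitian form.* Fix a point $s$ different from all $z_H$. On the line punctured at $s$ and the $z_H$, let $\mathbb V$ be the flat unitary bundle whose holomorphic sections are $a(z)(z-s)^{-c}$, with $a$ holomorphic and $V$-valued. Suppose the form $a(z)(z-s)^{-c}dz$ is square-integrable. Then $a$ is entire, because $t\kappa_H<1$ and $c<1$. It also vanishes at infinity, because $t+c=1$. So $a=0$.

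For a closed square-integrable $\mathbb V$-valued $1$-form $\eta$, put
$$Q(\eta)=\tfrac i2\int\eta\wedge\bar\eta=\|\eta^{1,0}\|^2-\|\eta^{0,1}\|^2 .$$
By Stokes' theorem, $Q$ is unchanged if we project $\eta$ orthogonally away from the differentials of compactly supported sections. The projection is harmonic, so its $(1,0)$-part is holomorphic and therefore zero. Hence $Q(\eta)\le0$.

*Step 2: $f$ is a Riesz potential.* The form $\omega=w\,(z-s)^{-1-c}dz$ is square-integrable away from $s$. Near $s$, in a parallel frame, it is the differential of
$$\Psi=\sum_{j\ge0}a_j(z-s)^{j-c},\qquad |a_0|^2=f(s)/c^2 .$$
Let $\chi$ be a cutoff function equal to $1$ near $s$, and put $\eta=\omega-d(\chi\Psi)$. Stokes' theorem gives
$$\int_{|z-s|>\epsilon}\frac{f(z)}{|z-s|^{2+2c}}\,dA=Q(\eta)+\frac\pi c f(s)\epsilon^{-2c}+o(1).$$
Equivalently,
$$\mathrm{p.v.}\int\frac{f(z)-f(s)}{|z-s|^{2+2c}}\,dA=Q(\eta)\le0 .$$
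This says that $(-\Delta)^cf\ge0$ away from the $z_H$. The distribution $(-\Delta)^cf$ is locally integrable, since $t\kappa_H+c<1$. Also $f\ge0$, and $f$ tends to zero at infinity. The Riesz decomposition theorem [Lan, Chapter I] now gives a positive measure $\mu$ with
$$f(z)=\int|z-s|^{-2t}\,d\mu(s).$$

*Step 3: the inequality.* Put
$$b(z)=-\frac tc\int|z-s|^{-2t}\,\frac{\overline{z-s}}{z-s}\,d\mu(s).$$
Then $|b|\le\frac tcf$, and $b_{\bar z}=f_z$ as distributions. So $u_{zz}-b$ is entire and tends to zero at infinity. Therefore $u_{zz}=b$, and we evaluate at $z=0$. ∎

### 4.3. Shrinking the link

Assume $\dim V\ge2$. Let $g_t=\operatorname{Re}h_t$, and let a dot denote $\partial/\partial t$.

**Proposition 4.4.** *The links $L_t$, $0\le t<1$, can be identified so that their metrics satisfy $-\frac2cg_t\le\dot g_t\le0$.*

*Proof.* We use a rescaling of Moser's vector field,
$$Y=-\tfrac14\operatorname{grad}\dot\rho-\tfrac1{2c}E .$$
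Differentiating the homogeneity of $\rho$ gives $E\dot\rho=2\dot\rho-2\rho/c$. Since $\operatorname{grad}\rho=2E$, it follows that $Y\rho+\dot\rho=0$. So the flow of $Y$ carries unit spheres to unit spheres.

The $(2,0)$-Hessian of $\rho$ for $\nabla^t$ vanishes. Writing $\nabla^t=d-t\Omega$, this reads $\rho_{ww}+t\,\partial\rho(\Omega(w)w)=0$. Differentiating in $t$ shows that the $(2,0)$-Hessian of $\dot\rho$ for $\nabla^t$ is $\rho_{ww}/t$. Hence
$$(\dot g+\mathcal L_Yg)(w,w)=-\tfrac1t\operatorname{Re}\rho_{ww}-\tfrac1c\,g(w,w). \tag{4.2}$$
By Proposition 4.3, this lies between $-\frac2cg(w,w)$ and $0$.

It remains to show that a trajectory $v(t)$ cannot reach a mirror $H$. Let $s_H$ be the reflection in $H$. The field $Y$ is $W$-invariant, so $s_Hv(t)$ is also a trajectory. Let $\delta(t)$ be the $g_t$-distance between the two. It is a continuous function of $t$.

For $t>0$, all cone angles are less than $2\pi$. So $(V,g_t)$ is a nonnegatively curved polyhedral space [BGP], in which a minimizing segment between regular points is regular. Flowing such a segment for a short time in either direction gives
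$$\delta(t')\le\delta(t)\bigl(1+|t'-t|/c+o(|t'-t|)\bigr).$$
Thus $\log\delta$ is Lipschitz on each interval $[0,t_1]$ with $t_1<1$, as long as the trajectory exists. The flow is therefore complete in both directions. It lifts to universal covers and extends to their completions. ∎

The flow commutes with scalars of modulus one. Euler's identity shows that (4.2) has no cross terms between the circle direction and its orthogonal complement. For $t$ near $1$, the pulled-back metrics on the unit sphere therefore have the form
$$g_t=c\,\bar g_t+c^2\theta^2,$$
where the connection form $\theta$ is independent of $t$ and $\bar g_t$ now denotes the pullback.

**Lemma 4.5.** *For $t$ near $1$, we have $|\partial_t\bar g_t|\le C\bar g_t$.*

*Proof.* The quadratic form $\beta(w,w)=\phi_{ww}+\phi_w^2$ has the radial direction in its kernel, so it descends to $\mathbb P(M)$. By (4.2), $\partial_t\bar g_t=-t^{-1}\operatorname{Re}\beta$. We bound $\beta$ in the charts of Lemma 4.2, where $\bar g_t$ is uniformly comparable to the flat product metric.

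First consider a holomorphic tensor whose norm is bounded near generic points of the mirrors. Its norm is plurisubharmonic on the regular part, and it extends across the mirrors and their intersections. Apply the maximum principle to small discs whose boundaries miss the mirrors. This bounds the norm locally, uniformly in $t$.

This observation applies to all holomorphic covariant tensors. It also applies to the difference of the two trivial connections defined by the model coordinates and by an affine chart of $\mathbb P(V)$. Indeed, the mirrors are linear in both systems, so the difference takes pairs of vectors tangent to a mirror to vectors tangent to that mirror.

Finally, $|\partial\rho'|^2=\rho'$, and Proposition 4.3 bounds the $(2,0)$-Hessian of $\rho'$ in the model coordinates. These estimates together bound $\beta$. ∎

### 4.4. Proof of Proposition E

We induct on the rank. In rank one, $X_t$ is the cone over a line. In higher rank, $L_t$ is locally CAT(1) by induction. Suppose some $L_t$ is not CAT(1). By Proposition 4.4 and Lemma 2.3, the same holds for all larger $t<1$. By Lemmas 4.5 and 2.3, $\ell(t)/\sqrt c$ stays bounded as $t\to1$.

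By Lemma 4.5, the pulled-back metrics $\bar g_t$ converge in the bi-Lipschitz sense. Their distance functions before pulling back converge uniformly to that of $\bar g_1$. By the Arzelà–Ascoli theorem, the limit is isometric to $(\mathbb P(V),\bar g_1)$, with mirrors corresponding to mirrors. Its completed cover $B$ is locally CAT(0) by Lemma 4.2 and induction. Hence $B$ is CAT(0).

The regular part of $L_t$ is a principal $\mathbb R$-bundle over the regular part of $B$, with connection $\theta$. We claim that a loop of length $l\le R$ in the base has holonomy at most $C_Rl$. For short loops, this holds because $\theta$ differs from a flat connection by a bounded form in each chart. A longer loop decomposes into boundedly many short ones, by coning it off in $B$ and moving the edges off the singular set.

Rescale $L_t$ so that its metric is $\bar g_t+c\,\theta^2$. It contains an isometrically embedded circle of length $l\le R$, with $R$ independent of $t$. Approximate the circle by a regular loop, and choose four equally spaced points $x_i$ on it, lying over $p_i\in B$. Let $\vartheta_i$ be the integral of $\theta$ along the loop from $x_1$ to $x_i$. The holonomy bound gives
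$$d(x_i,x_j)=\sqrt{d_B(p_i,p_j)^2+c(\vartheta_i-\vartheta_j)^2}+o(l)$$
as $t\to1$. This contradicts the quadrilateral inequality in $B\times\mathbb R$. ∎

## 5. Groups of finite type

Let $X=\mathbb C^q\times X'$, where $X'$ is a product of completed covers of Dunkl cones. Let $\rho$ be the squared norm on $X$. The associated *hyperbolic model* is $Z=\{\rho<1\}$, with the length metric given by $-\partial\bar\partial\log(1-\rho)$. Its regular part is locally complex hyperbolic space, with curvature in $[-4,-1]$.

**Lemma 5.1.** *Every hyperbolic model is CAT($-1$).*

*Proof.* We induct on $\dim X'$ and apply Theorem 2.4 to $D=Z\cap\mathbb C^q$. The Möbius transformations of the ball $D$ lift to isometries of $Z$, so we may move any point of $D$ to the origin.

In polar coordinates, the metric is
$$dr^2+\sinh^2r\,\bigl(g_L+\sinh^2r\,\theta^2\bigr),$$
where $g_L$ is the link metric and $\theta$ is dual to the unit Hopf field. So rays are the unique geodesics from the origin, and $D$ is convex. The tangent cone at the origin is $X$, which is CAT(0) by Proposition E.

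Let $x=(0,x')$ be at distance $r>0$ from $D$. The Euclidean length element is at most $\sqrt{1-\rho}$ times the hyperbolic one. Hence the ball of radius $\lambda r$ about $x$ has Euclidean radius $O(\lambda|x'|)$. By homogeneity and compactness, for one small $\lambda$ every such ball lies well inside a product chart with a smaller singular factor. By (4.1), it is a ball in a smaller hyperbolic model, so it is CAT($-1$).

These statements persist in an ultrapower of $Z$. We may therefore assume that $Z$ is geodesic, since a complete length space with CAT($-1$) ultrapower is CAT($-1$).

Consider a triangle with a vertex at the origin and opposite side $\gamma$. Suppose first that $\gamma$ misses $D$. The radial segments from $\epsilon\gamma$ to $\gamma$ form a compact family in the locally CAT($-1$) region. Triangulate this family finely, with all vertices on finitely many of the segments, and glue the comparison triangles. Every interior vertex lies on a geodesic, so it has angle at least $2\pi$ and the resulting disc is CAT($-1$). Letting $\epsilon\to0$ gives the comparison inequality for the triangle.

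By continuity, the same holds if only an endpoint of $\gamma$ lies in $D$. It also holds if $\gamma\subset D$. Alexandrov's lemma gives the general case. ∎

*Proof of Theorem D(1).* Choose $t$ slightly larger than $1$. By Lemma 4.2, the metric $(t-1)\bar g_t$ on $\mathbb P(M)$ is locally modeled on hyperbolic models. Its completed cover is CAT($-1$) by Lemma 5.1 and the Cartan–Hadamard theorem. The group $\overline P_\Gamma$ acts with compact quotient $\mathbb P(V)$. Its point stabilizers are fundamental groups of reflection arrangement complements of smaller rank. ∎

## 6. The Artin complex

### 6.1. Changing the angles

Let $N$ be the symmetric matrix with zero diagonal and entries $\cos(\pi/m_{ss'})$ elsewhere. Put $Q_\tau=1-\tau N$. When $Q_\tau$ is positive definite, let $\mathcal D_\Gamma(\tau)$ be the Artin complex built from the spherical simplex whose inward unit normals $n_s$ have Gram matrix $Q_\tau$.

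**Proposition 6.1.** *If $0<\tau\le1$ and $Q_\tau$ is positive definite, then $\mathcal D_\Gamma(\tau)$ is CAT(1).*

*Proof.* We induct on $n$, and we may assume that $\Gamma$ is connected.

First let $\Gamma$ be of finite type and $\tau=1$. The preimage of the real subspace in $X_0$ is the cone over $\mathcal D_\Gamma(1)$. The maps $x+iy\mapsto x+i\lambda y$, for $0<\lambda\le1$, preserve $M$ and lift to $1$-Lipschitz maps of $X_0$. As $\lambda\to0$, they converge to a retraction onto this cone. The cone is therefore convex in $X_0$, and it is CAT(0) by Proposition E. Compare [All].

For $n=2$, decreasing $\tau$ lengthens the edges of a graph, and this graph is a tree if the label is $\infty$. So assume $n\ge3$. The complex is locally CAT(1) by induction.

Identify the simplices radially, using the coordinates $x_s=\langle x,n_s\rangle$. In these coordinates, the inner product has matrix $J=Q_\tau^{-1}$, and $dJ/d\tau=JNJ$. The matrix $J=\sum\tau^jN^j$ has nonnegative entries, as does the inverse of every principal submatrix of $Q_\tau$.

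A closed geodesic projects to a unit-speed path $x$ in the simplex, with $x''+x=\sum_i\xi_i\delta_{u_i}$. Suppose the break at time $u_i$ lies on exactly the facets in $T$. Then $\xi_i$ is the sum of two directions pointing into the simplex, and their components along the face cancel. Thus $\xi_i=\sum_{s\in T}\nu_{i,s}n_s$, with $\langle\xi_i,n_s\rangle\ge0$ for $s\in T$. It follows that $\nu_i\ge0$. The derivative of the length with respect to $\tau$ is
$$\frac12\int\bigl(x'^{\top}JNJx'-x^{\top}JNJx\bigr)=-\frac12\sum_i\bigl(Jx(u_i)\bigr)^{\top}N\nu_i\le0 .$$
By Lemma 2.3, a failure of CAT(1) persists as $\tau$ increases. In finite type, this contradicts the case $\tau=1$.

Otherwise, $Q_\tau$ first degenerates at some $\tau^*\le1$. By the Perron–Frobenius theorem, $Q_{\tau^*}$ is the Gram matrix of a Euclidean simplex, and its proper principal submatrices are positive definite. The resulting Euclidean complex is CAT(0), by induction and the Cartan–Hadamard theorem. After rescaling, $\mathcal D_\Gamma(\tau)$ converges to it in the bi-Lipschitz sense. For $\tau$ near $\tau^*$, an isometrically embedded circle would contradict the quadrilateral inequality. ∎

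In affine type, $\tau^*=1$. The proof then shows that the Euclidean Artin complex is CAT(0) for $n\ge3$.

*Proof of Theorem D(3).* Here $n\ge3$ and $\tau^*<1$. For $\tau$ slightly larger than $\tau^*$, the matrix $Q_\tau$ is the Gram matrix of a compact hyperbolic simplex. The links of the resulting complex are CAT(1) by Proposition 6.1, so the complex is CAT($-1$). The quotient by $A_\Gamma$ is the simplex. ∎

### 6.2. Folding

The following argument is in the spirit of Crisp's work on symmetrical subgroups [Cri].

**Lemma 6.2.** *The Artin groups of types $\tilde B_r$, $\tilde C_r$, $\tilde F_4$ and $\tilde G_2$ embed in those of types $\tilde D_{r+1}$, $\tilde D_{r+2}$, $\tilde E_6$ and $\tilde D_4$, respectively.*

*Proof.* In each case, the first graph $\Gamma'$ is obtained from the second graph $\Gamma$ by folding along a symmetry $\gamma$. Sending an orbit of generators to its product defines a homomorphism $A_{\Gamma'}\to A_\Gamma$. For each proper invariant $T\subset S$, it identifies the corresponding parabolic subgroup with the fixed subgroup $A_T^\gamma$ [Cri].

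Suppose $U\subseteq T$ is also invariant. We claim that every invariant coset $gA_U\subseteq A_T$ contains a fixed element. After multiplying by a central power of the Garside element of $A_T$, we may assume the coset contains positive elements. These are closed under greatest common prefixes, so they have a unique least element, which is fixed.

It follows that the natural map from $\mathcal D_{\Gamma'}$ to the fixed set $\mathcal D_\Gamma^\gamma$ is an isomorphism on the star of every simplex. The fixed set is convex in a CAT(0) space, so this map is a covering of a simply connected space. It is therefore injective. Since $A_{\Gamma'}$ acts freely on top-dimensional simplices, the homomorphism is injective. ∎

## 7. Groups of affine type

### 7.1. The hyperbolic structure

Let $R$ be a root system of type $D_r$ or $E_r$, where $r=n-1\ge4$ and roots have square length $2$. Identify its complex span $\mathfrak h$ with the dual space, and write $|\xi|^2=(\xi,\xi)$ for the bilinear form. Let $T$ be the quotient of $\mathfrak h$ by $2\pi i$ times the weight lattice, and let $T^\circ$ be the complement of the mirrors $e^\alpha=1$. Then $\pi_1(T^\circ)$ is commensurable with the affine Artin group.

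Let $\omega$ be the fundamental weight of the branch node, and put $w(\xi)=(\omega,\xi)$. We have $|\omega|^2=r-2$ in type $D_r$, and $|\omega|^2=6,12,30$ in types $E_6,E_7,E_8$.

**Theorem 7.1** ([HL]; see also [She]). *The system*
$$\partial_\xi^2f+\frac k2\sum_{\alpha>0}\alpha(\xi)^2\coth(\alpha/2)\,\partial_\alpha f+k^2|\omega|^2|\xi|^2f=0\qquad(\xi\in\mathfrak h)$$
*has an $(r+1)$-dimensional space of local solutions on $T^\circ$. For small $k>0$, its monodromy preserves a Hermitian form of signature $(r,1)$. The projective evaluation map is then a multivalued local biholomorphism into the associated ball.*

Fix a small $k>0$, and give $T^\circ$ the resulting complex hyperbolic metric. To describe its completion, we rewrite the system in coordinates adapted to the three legs of the diagram.

Let the $l$th leg have $p_l$ nodes, counting the branch node, so that $\sum p_l=r+2$. Number its fundamental weights $\omega_1,\dots,\omega_{p_l}=\omega$ from the outer end. Put $\epsilon_a=\omega_a-\omega_{a-1}$, with $\omega_0=0$, and put $\xi_a=(\epsilon_a,\xi)$. We usually suppress the index $l$.

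The roots with $w(\alpha)=0$ are the differences $\epsilon_a-\epsilon_b$ within a leg. Moreover,
$$\sum_a\epsilon_a=\omega\ \text{ on each leg},\qquad |\xi|^2=\sum_l\sum_a\xi_a^2-w(\xi)^2 .$$

**Lemma 7.2.** *For every $\xi\in\mathfrak h$,*
$$\sum_{w(\alpha)>0}\alpha(\xi)^2\alpha=4w(\xi)\xi+\sum_l\sum_{a\ne b}(\xi_a-\xi_b)^2\epsilon_a .$$

*Proof.* By the preceding relations, this is one third of the gradient of the identity
$$\sum_{w(\alpha)>0}\alpha(\xi)^3=3w|\xi|^2-w^3+\sum_lp_l\sum_a\xi_a^3 .$$
Both sides are invariant under the simple reflections other than the one in the branch root $\alpha_0$. We show that their difference is invariant under that reflection too.

Add $\sum_l\sum_{a<b}(\xi_a-\xi_b)^3$ to both sides, and work modulo invariants of this reflection. The left side becomes $\sum_{\alpha>0}\alpha^3\equiv\alpha_0^3$. The coordinates $\xi_a$ with $a<p_l$ are invariant. Let $D$ be their sum over all three legs, so that $\alpha_0=2w-D$. Substituting $\xi_{p_l}=w-\sum_{a<p_l}\xi_a$ reduces the right side to
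$$8w^3-6w^2D=\alpha_0^3+\tfrac32\alpha_0^2D-\tfrac12D^3\equiv\alpha_0^3 .$$
The difference of the two sides is thus a Weyl-invariant cubic. In types $D$ and $E$, it must vanish. ∎

Replace $f$ by $e^{kw}f$. This twists the monodromy by a unitary character and does not change the metric. Use Lemma 7.2 and its inner product with $\omega$, together with $\coth(\alpha/2)=1+2/(e^\alpha-1)$. At a point $z$, the system becomes
$$\partial_\xi^2f+k\sum_l\sum_{a\ne b}\frac{(\xi_a-\xi_b)^2}{1-e^{z_b-z_a}}\,\partial_{\epsilon_a}f+k\sum_{w(\alpha)>0}\frac{\alpha(\xi)^2}{e^\alpha-1}\bigl(\partial_\alpha-kw(\alpha)\bigr)f=0. \tag{7.1}$$
On $T^\circ\times\mathbb C$, with fiber coordinate $s$, the functions $e^sf$ are affine coordinates for a flat torsion-free connection. This connection has a parallel form $h$ of signature $(r,1)$. We have $\nabla\partial_s=\mathrm{id}$ and $h(\partial_s,\partial_s)<0$.

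### 7.2. The boundary

The cone spanned by all the $\epsilon_a$ is the union of the Weyl chambers containing $\omega$. Its Weyl translates form a complete fan. Let $\overline T$ be the associated toric variety, and let $T^*$ be the complement of its torus-fixed points.

A proper face of our cone omits at least one $\epsilon_a$ from each leg. Up to the Weyl group, it is spanned by $\epsilon_1,\dots,\epsilon_{j_l}$ on each leg, where $0\le j_l<p_l$. Its chart is $\prod_l\mathbb C^{j_l}\times T'$, with coordinates
$$x_a=e^{z_{j_l+1}-z_a}\qquad(a\le j_l).$$
Here $T'$ is the adjoint torus of the root system $R'$ obtained by deleting the first $j_l$ nodes of each leg. In particular, $T^*$ is smooth.

**Proposition 7.3.** *At each point of $T^*$, the local fundamental group is a pure finite-type Artin group of rank at most $r$, and it injects into $\pi_1(T^\circ)$. The completed cover is locally a hyperbolic model.*

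*Proof.* Consider a point of $\{0\}\times T'$. Near it, the removed divisors are $x_a=0$, the divisors $x_a=x_b$ within a leg, and the mirrors of $R'$ through the point. They form a product of reflection arrangements.

To prove injectivity, forget all other mirrors. The factors $\mathbb C^{j_l}$ then retract to neighborhoods of their origins. The local group of the last factor lifts to the universal cover of $T'$, where we forget all hyperplanes missing the chosen lift of the point.

Now pass to the local cover $x_a=u_a^2$, and use logarithmic coordinates on $T'$. Then $\partial_{\epsilon_a}=-\frac12u_a\partial_{u_a}$ for $a\le j_l$. The operator $\partial_\xi^2$ in (7.1) becomes the coordinate Hessian plus $\sum u_a^{-1}du_a^2\,\partial_{u_a}$.

For $a,b\le j_l$, the $(a,b)$-term of the first sum in (7.1) is
$$k\left(\frac{(du_a-du_b)^2}{u_a-u_b}+\frac{(du_a+du_b)^2}{u_a+u_b}-\frac{2\,du_a^2}{u_a}\right)\partial_{u_a}.$$
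For $a\le j_l<b$, the $(a,b)$-term is $-2k\,u_a^{-1}du_a^2\,\partial_{u_a}$ plus a holomorphic term, and the $(b,a)$-term is holomorphic.

In the second sum, a root outside $R'$ contributes a holomorphic term. Indeed, $e^{-\alpha}$ is divisible by $u_a^2$ whenever $d\alpha$ has a pole along $u_a=0$. Finally, each mirror of $R'$ through the point has residue $k\,d\alpha\otimes(\partial_\alpha-kw(\alpha)\partial_s)$. The vector in this formula is linear in $\alpha$ and has no $u$-component at the point.

After a linear change of coordinates, the scaling limit is therefore a Dunkl product. Each leg with $j_l>0$ contributes a factor of type $B_{j_l}$. Its residues have trace $2k$ along $u_a=\pm u_b$ and $1-2k(p_l-1)$ along $u_a=0$. Its weight is
$$1-2k(p_l-j_l)\in(0,1).$$
The other factors have weight $k$ times a Coxeter number, which is less than $1$ for small $k$.

Apply Lemma 4.1 and formula (4.1) to the field $\partial_s$, for which $e\ne0$. We obtain $h_0(e+z,e+z)\le0$ for all small $z$. Since $h_0$ is nondegenerate, this forces $h_0(e,e)<0$. The form $h$ has only one negative direction, so it is positive on $e^\perp$ and on every Dunkl factor. On the slice $z\perp e$, the metric consequently has potential $-\log(1-\rho')$, where $\rho'$ is the squared norm on a product. This is a hyperbolic model. ∎

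### 7.3. The cusps

The torus-fixed point corresponding to $\omega$ has a basis of neighborhoods $U_b$, given in $T$ by
$$\operatorname{Re}\alpha>b\quad\text{whenever } w(\alpha)>0 .$$
For $b>0$, only the mirrors with $w(\alpha)=0$ meet $U_b$. Translation along $\omega$ shows that $U_b\cap T^\circ$ is homotopy equivalent to the complement of these mirrors in $T$. That complement is
$$\mathbb C^*\times\prod_l\{[x]\in\mathbb P^{p_l-1}: x_a\ne0,\ x_a\ne x_b\}.$$
Its fundamental group is $\mathbb Z\times\prod_l\overline P_{A_{p_l}}$. Forgetting the other mirrors shows that this group injects into $\pi_1(T^\circ)$. Let $\zeta$ generate the first factor.

**Lemma 7.4.** *The holonomy of $\zeta$ fixes no point of the ball. The displacement of $\zeta$ on the corresponding component over $U_b$ tends uniformly to zero as $b\to\infty$.*

*Proof.* Restrict (7.1) to the punctured disc $z+\lambda\omega$, with coordinate $e^{-\lambda}$. Polarizing gives $\partial_\omega\partial_\xi f=O(e^{-\lambda})$, in the sense of a linear system for $(f,df)$. The residue of this system is, up to sign, the nonzero nilpotent map $(f,df)\mapsto(\partial_\omega f,0)$. The holonomy is therefore a nontrivial unipotent, which fixes no point of the ball.

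For $z\in U_b\cap T^\circ$, the half-plane $\operatorname{Re}\lambda>-b/\max_\alpha w(\alpha)$ maps into $T^\circ$ and develops holomorphically into the ball. By the Schwarz lemma, the path from $\lambda=0$ to $\lambda=2\pi i$ has length $O(1/b)$. ∎

*Proof of Theorem D(2).* No path of finite length tends to a torus-fixed point. Otherwise, by Lemma 7.4, its development would converge to a point of the ball fixed by the holonomy of $\zeta$. Thus $T^*$ is complete. By Proposition 7.3 and Lemma 5.1, the completed cover $X$ of $T^\circ$ is CAT($-1$).

It remains to construct the cusps. Remove from $T^*$ disjoint neighborhoods $U_b$ of the torus-fixed points. Let $K$ be the closed $100$-neighborhood of what remains; it is compact. By compactness and the local models, there is $\eta>0$ such that any deck transformation moving a point over $K$ by at most $\eta$ has a fixed point.

For each component $U$ over a removed neighborhood, let $\zeta_U$ be its central element, and put
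$$C_U=\{x\in X: d(x,\zeta_Ux)\le\eta\}.$$
This set is closed and convex, and it contains all sufficiently deep points of $U$. It misses the preimage of $K$, because $\zeta_U$ has no fixed point. Being connected, it lies in $U$, at distance at least $100$ from the complement of $U$. Its stabilizer is that of $U$, since $\zeta_U$ is central in that group. The sets $C_U$ are the required cusps. ∎

## 8. The dimension bound

*Proof of Theorem A.* We induct on $n$; the case $n=1$ is clear. Asymptotic dimension is subadditive under products, so we may assume that $A_\Gamma$ is irreducible.

In finite type, Theorems C and D(1) give
$$\operatorname{asdim}A_\Gamma\le1+3(n-1)^2+2(2n-2)+3\le3n^2 .$$
This proves the finite-type statement in every rank.

In types $\tilde D$ and $\tilde E$, put $r=n-1\ge4$. The point stabilizers in Theorem D(2) have dimension at most $3r^2$. The cusp stabilizers have dimension at most
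$$1+3\sum p_l^2\le1+3\bigl((r-2)^2+8\bigr)\le3r^2 .$$
Theorem C gives $\operatorname{asdim}A_\Gamma\le3r^2+4r+3\le3n^2$.

The group of type $\tilde A_{n-1}$ embeds in the finite-type group of type $B_n$ [KP]. Every other affine group has $n\ge3$. By Lemma 6.2, it embeds in a group of type $\tilde D$ or $\tilde E$ of rank at most $n+2$. Its dimension is thus at most $3(n+2)^2\le9n^2$.

In all remaining cases, Theorems C and D(3) give
$$\operatorname{asdim}A_\Gamma\le9(n-1)^2+2(n-1)+3\le9n^2 .\qquad∎$$
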